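\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\sheaf}{\mathcal{O}}
\newcommand{\Th}{\hat{\mathcal{T}}_g}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\chr}{char}

\begin{document}

\title{Rationality of all tetragonal strata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H45, Secondary 14H10, 14E08}
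\keywords{tetragonal curve, Schreyer stratum, Maroni locus, rationality}

\begin{abstract}
We prove that every nonempty Schreyer stratum in the moduli space of
tetragonal covers of genus $g\geq7$ is rational, over an arbitrary field.
\end{abstract}

\maketitle


\section{Introduction}\label{sec:intro}

Let $k$ be a field and $g\geq7$. We write $\Th$ for the moduli space over $k$ of
separable covers $C\to\proj^1$ of degree $4$, with $C$ a smooth curve of genus $g$,
taken up to automorphisms of $\proj^1$.
Such a cover determines vector bundles $E$ and $F$ on $\proj^1$ of ranks $3$ and $2$:
the curve lies in the scroll $\proj E$, and $F$ records the degrees of the two relative
conics that cut it out (\cite{Sc}, \cite{C-E}).
Fixing $E$ and $F$ gives the \emph{Schreyer strata} $\Th(E,F)$.
The dense stratum is birational to the tetragonal locus $\mathcal{T}_g\subset\mathcal{M}_g$.
Over $\C$, it was shown to be rational by B\"ohning, Bothmer and Casnati \cite{B-B-C} for $g=7$,
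and by Ma \cite{Ma1} for $g\equiv1,2,5,6,9,10$ modulo $12$ with $g\ne9,45$.
We show that no restriction on the genus, the stratum or the field is needed.

\begin{theorem}\label{main}
Let $k$ be any field and $g\geq7$. Then every nonempty stratum $\Th(E,F)$ is rational over $k$.
\end{theorem}

\begin{corollary}\label{cor}
$(1)$ The locus $\mathcal{T}_g$ is rational over $k$ for every field $k$ and every $g\geq7$.

$(2)$ Let $\chr k=0$ and $g\geq10$. If the curves of a stratum are neither hyperelliptic nor bielliptic,
its image in $\mathcal{M}_g$ is rational over $k$.
\end{corollary}

The theorem applies to the dense stratum of each component of a Maroni locus (fixed $E$)
or of a syzygy locus (fixed $F$), whatever its codimension.
It includes the strata of covers that factor through a double cover.
Among the special strata, those of curves of bidegree $(\gamma,4)$ on $\proj^1\times\proj^1$ with $\gamma\geq5$
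were known to be rational over $\C$ by \cite{Ma2}; see also \cite{C-dC} for related spaces in genus $7$ and $8$.
We do not settle the rationality of the bielliptic locus in $\mathcal{M}_g$,
over which the corresponding stratum has one-dimensional fibers.

Each stratum is birationally a quotient $V/G$ of a linear representation.
As in \cite{B-B-C} and \cite{Ma1}, we combine invariant filtrations, the no-name lemma and Miyata's theorem.
The congruence condition of \cite{Ma1} comes from the need to linearize certain bundles under $\aut(\proj E)$.
We avoid it by keeping $\aut(F)$ in the group.
We bound the level of stable rationality for $G$ by $9$, uniformly in $E$, $F$ and $k$.
It is then enough to write $V$ as an affine bundle of sufficiently large rank
over a suitable variety on which $G$ still acts almost freely.
Two strata of genus $9$ need a further step, in which the base $\proj^1$ is regarded
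as a variable conic on a Severi--Brauer surface.

In \S\ref{sec:strata} we describe the strata and deduce Corollary \ref{cor}.
\S\ref{sec:technique} contains the rationality criterion.
Theorem \ref{main} is proved in \S\ref{sec:unique}--\S\ref{sec:double},
according to the conic bundles that contain the curve.

\vspace{0.3cm}

\textbf{Notation.}
We put $V_m=H^0(\sheaf_{\proj^1}(m))$, and $\Gr(r,M)$ is the Grassmannian of $r$-dimensional subspaces of $M$.
The symbol $Y/G$ denotes a variety with function field $k(Y)^G$, and $\sim$ is birational equivalence over $k$.
General points are geometric points, and stabilizers are group schemes.
An action is \emph{almost free} if the stabilizer of a general point is trivial.


\section{Tetragonal strata}\label{sec:strata}

\subsection{Pairs of relative conics}\label{ssec:pairs}

We use the structure theorem of Casnati and Ekedahl (\cite{C-E} Theorem 4.4),
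in its form over an arbitrary base (\cite{Wo}, \cite{L-V-W} \S3, \S4).
It says that Gorenstein covers of degree $4$ of a scheme are equivalent to the following data:
bundles $E,F$ of ranks $3,2$, an isomorphism $\det E\simeq\det F$,
and a section of $\Sym^2E\otimes F^{\vee}$ whose zero scheme in $X={\rm Proj}\Sym E$ has finite fibers.
The cover is this zero scheme, and $E^{\vee}=\pi_{\ast}\sheaf_C/\sheaf$ for the covering map $\pi$.
In our situation
\begin{equation*}
E=\sheaf(e_1)\oplus\sheaf(e_2)\oplus\sheaf(e_3), \qquad F=\sheaf(f_1)\oplus\sheaf(f_2)
\end{equation*}
have degree $g+3$, where $e_1\leq e_2\leq e_3$ and $f_1\leq f_2$. Put
\begin{equation*}
V=H^0(\Sym^2E\otimes F^{\vee}), \qquad G=\aut(\proj^1,E,F,\det E\simeq\det F).
\end{equation*}
The stratum $\Th(E,F)$ is by definition the coarse moduli space of $[V^{\circ}/G]$,
where $V^{\circ}\subset V$ is the open set of smooth, geometrically connected, separable covers.
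When nonempty, it is birational to $V/G$.

An element of $V$ is a pair of quadratic forms
\begin{equation*}
p=\sum_{i\leq j}p_{ij}x_ix_j, \qquad q=\sum_{i\leq j}q_{ij}x_ix_j,
\end{equation*}
where $p_{ij}$ and $q_{ij}$ are binary forms of degrees $e_i+e_j-f_2$ and $e_i+e_j-f_1$. We set
\begin{equation*}
\alpha=e_2-e_1, \quad \beta=e_3-e_2, \quad \gamma=f_2-f_1, \quad d=e_1+e_2-f_2, \quad a=d-\alpha+\gamma.
\end{equation*}
Then $\deg q_{ij}=\deg p_{ij}+\gamma$, $\deg q_{11}=a$, and
\begin{equation}\label{eqn:degrees}
(\deg p_{ij})=
\begin{pmatrix} d-\alpha & d & d+\beta \\ & d+\alpha & d+\alpha+\beta \\ & & d+\alpha+2\beta\end{pmatrix},
\end{equation}
\begin{equation}\label{eqn:genus}
6d+2\alpha+4\beta+3\gamma=g+3\geq10.
\end{equation}

The group $G$ is the quotient of $\GL_2\ltimes(\aut E\times\aut F)$ by a two-dimensional central torus
which acts trivially on $V$.
Here $\aut E$ acts by substitutions $x_i\mapsto\sum_ju_{ij}x_j$ with $\deg u_{ij}=e_j-e_i$.
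If $\gamma=0$, then $\aut F=\GL_2$ acts linearly on the pair $(p,q)$.
If $\gamma>0$, then $\aut F$ is generated by the scalings of $p$ and $q$ and by
\begin{equation*}
U_F=\{\,q\mapsto q+cp \mid c\in V_{\gamma}\,\},
\end{equation*}
which is normal in $G$. In both cases $\aut F$ is the kernel of $G\to\aut(X)$.

\begin{lemma}\label{inequalities}
If $\Th(E,F)$ is nonempty, then $a\geq0$ and $d+\alpha\geq0$. If moreover $d+\beta<0$, then $a=0$.
\end{lemma}

\begin{proof}
If $a<0$, the curve $C$ contains the section $x_2=x_3=0$.
If $d+\alpha<0$, then $x_3$ divides $p$, so the generic fiber of $C$, being integral, lies on a line.
This is impossible for a complete intersection of two conics.
If $d+\beta<0$, the surface $p=0$ is singular along $x_2=x_3=0$.
Then $C$ must avoid this section, so $q_{11}$ has no zero.
\end{proof}

From now on the stratum is assumed nonempty. We divide the cases as follows.

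\begin{center}
\begin{tabular}{ll}
$\gamma>0$, $d+\beta\geq0$, $(d,\alpha,\beta)\ne(0,0,0)$ & \S\ref{sec:unique} \\
$\gamma=0$, $(\alpha,\beta)\ne(0,0)$ & \S\ref{sec:pencil} \\
$\alpha=\beta=0$, and $\gamma=0$ or $d=0$ & \S\ref{sec:tensor} \\
$d+\beta<0$ & \S\ref{sec:double}
\end{tabular}
\end{center}

\noindent
In every characteristic the singular fibers of $p=0$ are given by the discriminant
\begin{equation*}
\Delta(p)=4p_{11}p_{22}p_{33}+p_{12}p_{13}p_{23}-p_{11}p_{23}^2-p_{22}p_{13}^2-p_{33}p_{12}^2.
\end{equation*}

\begin{lemma}\label{disc}
Let $d\geq0$. If $p$ is general among the forms with degrees \eqref{eqn:degrees},
or among those with $p_{11}=0$, then $\Delta(p)$ is a general form of degree $3d+\alpha+2\beta$.
\end{lemma}

\begin{proof}
Take $p_{11}=0$ and $p_{12},p_{13}$ without common zero.
Then $(p_{22},p_{23},p_{33})\mapsto\Delta(p)$ comes from a surjection of vector bundles on $\proj^1$.
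Its kernel consists of the multiples of $p_{12}x_2+p_{13}x_3$,
so it is $\sheaf(\alpha)\oplus\sheaf(\alpha+\beta)$ and has no $H^1$.
Hence the map is surjective on global sections.
\end{proof}

\subsection{The images in $\mathcal{M}_g$}

We deduce Corollary \ref{cor} from Theorem \ref{main}.
Two distinct pencils of degree $4$ give a map $\nu\colon C\to\proj^1\times\proj^1$.
Either $\nu$ has degree $2$ onto a curve of bidegree $(2,2)$,
or it is birational onto a curve of bidegree $(4,4)$ and $g\leq9$.
So the strata in (2) inject into $\mathcal{M}_g$, which proves (2).

For (1), note that a curve with an inseparable map of degree $4$ to $\proj^1$ is hyperelliptic.
A separable cover has a torsion normal sheaf of length $2g+6$, so $\Th$ has pure dimension $2g+3$.
It is nonempty, since it contains composites of double covers.
In characteristic $0$ it is irreducible, and the dense stratum is the one with $E,F$ balanced
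(\cite{A-C}, \cite{Ma1} \S3).
The set $V^{\circ}$ is open in an affine space over $\Z$.
So a stratum that is nonempty over $k$ is nonempty over $\C$, of the same dimension $\dim V-\dim G$.
Therefore the balanced stratum is dense over every field.

On this stratum $e_1\geq3$, so $h^0(\pi^{\ast}T_{\proj^1})=3$.
This shows that the map to the moduli stack of curves is unramified, and it excludes $\deg\nu=2$.
If $\nu$ is birational, its normal sheaf has degree $2g+14$,
and the length of its torsion is at most the degree $2(9-g)\leq4$ of the conductor.
This sheaf is thus nonspecial, and such curves depend on at most $(g+15)-6<2g+3$ parameters.
So a general tetragonal curve has a unique pencil.
It then has no automorphisms, because the proofs below show that $G$ acts almost freely on $V$
when $E,F$ are balanced.
Hence the balanced stratum is birational to $\mathcal{T}_g$. \qed


\section{Techniques for rationality}\label{sec:technique}

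We use two standard methods for a smooth linear algebraic group $G$.
If $G$ acts almost freely on $W$, a dense open subset of $W$ is a $G$-torsor over a model of $W/G$
(\cite{B-F} Theorem 4.7), and equivariant bundles descend.
Thus an equivariant affine bundle $Y\to W$ of rank $n$ satisfies $Y/G\sim\A^n\times(W/G)$
(the no-name lemma, \cite{B-K}).
If $Y\dashrightarrow G/G_0$ is equivariant with fiber $Y_0$, then $Y/G\sim Y_0/G_0$ (the slice method).

\subsection{Towers}

Call an affine group scheme \emph{triangular} if each of its finite-dimensional representations
has a complete invariant flag over $k$.
This holds if it has a unipotent normal subgroup with diagonalizable quotient.

A \emph{$G$-tower} is a $G$-variety obtained from a Grassmannian of a $G$-representation, possibly a point,
by finitely many steps of two kinds.
One may pass to a dense invariant open subset.
One may also pass from $Y$ to an equivariant affine bundle over $Y$
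whose bundle of translations is an equivariant subquotient of $Y\times M$, for some representation $M$.
The following is Miyata's argument \cite{Mi}.

\begin{lemma}\label{Miyata}
If $T$ is triangular and $Y$ is a $T$-tower, then $Y/T$ is rational.
\end{lemma}

\begin{proof}
In $\Gr(r,M)$, the complements of an invariant subspace $M'$ of codimension $r$
form an invariant affine space under $\Hom(M/M',M')$.
An invariant flag of a representation induces generically a complete flag of any subquotient bundle.
So $Y$ is birationally an iterated equivariant affine line bundle over a point.
It suffices to show that $K(x)^T$ is purely transcendental over $K^T$
when $T$ preserves the field $K$ and acts on $x$ by affine substitutions.

Division by a polynomial with invertible leading coefficient is unique over any ring,
and commutes with affine substitutions.
Hence the polynomial part of an invariant function is invariant, even for nonreduced $T$.
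By continued fractions, $K(x)^T$ is generated by invariant polynomials.
If some of these have positive degree, let $h$ be one of least positive degree.
Division by $h$ shows that they all lie in $K^T[h]$.
\end{proof}

We say that $G$ has \emph{level} $\leq\ell$ if it has a triangular subgroup scheme $T$ of codimension $\leq\ell$
such that $\mathcal{P}/T$ is $K$-rational for every field $K\supset k$ and every $G$-torsor $\mathcal{P}$ over $K$.

\begin{proposition}\label{criterion}
Let $G$ have level $\leq\ell$, and let $W$ be an almost free $G$-tower.
Then $\A^{\ell}\times(W/G)$ is rational.
In particular, $Y/G$ is rational for every equivariant affine bundle $Y\to W$ of rank $\geq\ell$.
\end{proposition}

\begin{proof}
The generic fiber of $W/T\dashrightarrow W/G$ is rational of dimension $\leq\ell$,
and $W/T$ is rational by Lemma \ref{Miyata}. The last assertion follows from the no-name lemma.
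\end{proof}

\subsection{Bounds for the level}

Levels are subadditive in products.
If $U\subset G$ is a unipotent normal subgroup, the level of $G$ is at most that of $G/U$:
take the preimage of $T$.

\begin{lemma}\label{level rank one}
A split reductive group of semisimple rank one has level $\leq3$.
\end{lemma}

\begin{proof}
Such a group is the product of a split torus with $\SL_2$, $\GL_2$ or $\PGL_2$.
For $\SL_2$ and $\GL_2$ all torsors are trivial, and we take a Borel subgroup.
In $\PGL_2$ take $\Xi=\mu_2\times\Z/2$, generated by the $2$-torsion of the diagonal torus
and the exchange of coordinates.
It is triangular, since $\Z/2$ is either diagonalizable or unipotent.
Let $\mathcal{P}$ correspond to a quaternion algebra $Q$.
Then $\mathcal{P}/\Xi$ parametrizes pairs of an \'etale quadratic subalgebra of $Q$
and a line spanned by a unit that induces the conjugation on it.
This is open in the projectivization of a rank $2$ vector bundle over an open subset of $\proj(Q/K)=\proj^2$.
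\end{proof}

Now let $G$ be the group of \S\ref{ssec:pairs}.
A \emph{block} is a maximal summand $\sheaf(m)^{\oplus r}$ in the decomposition of $E$ or of $F$.
The reductive quotient of $G$ is isomorphic to the subgroup $L$ preserving every block.

\begin{lemma}\label{level}
The following bounds hold for $L$, hence for $G$ and its quotients by unipotent normal subgroups.

$(1)$ If $mr$ is odd for some block, the level is at most $1+\sum\binom{r}{2}$.

$(2)$ Otherwise it is at most $3+\sum_{m\ {\rm even}}\binom{r}{2}+\sum_{m\ {\rm odd}}3$.

\noindent
The sums run over the blocks. In particular, the level is always $\leq9$.
It is $\leq6$ if $\gamma>0$, and $\leq4$ if $\gamma=1$.
\end{lemma}

\begin{proof}
The adjoint group of $L$ is $\bar{L}=\PGL_2\times\prod\PGL_r$.
An $L$-torsor over $K$ gives a conic $P$ and, for each block, a bundle on $P$ that is geometrically $\sheaf(m)^{\oplus r}$.
The associated $\PGL_r$-torsor has Brauer class $m[P]$.
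In case (1) the class $[P]$ is killed by $2$ and by an odd number.
So the $\bar{L}$-torsor is trivial, and we take for $T$ a Borel subgroup.

In case (2) the blocks with $m$ odd have rank $2$.
Writing them as $\sheaf(m)\otimes V_1$, we get a $\PGL_2$-linearization of every block, hence an embedding $\PGL_2\subset L$.
Let $T_0\subset L$ be the preimage of $\prod_{m\ {\rm even}}B_r$, where $B_r\subset\PGL_r$ is a Borel subgroup.
It commutes with this $\PGL_2$, and $T=\Xi\times T_0$ is triangular. We have
\begin{equation}\label{eqn:L/T}
L/T=(\PGL_2/\Xi)\times\prod_{m\ {\rm even}}(\PGL_r/B_r)\times\prod_{m\ {\rm odd}}{\rm Isom}(\proj^1,\proj^1).
\end{equation}
After twisting, the first factor is rational by the proof of Lemma \ref{level rank one}, and the flag varieties remain split.
Each remaining factor becomes ${\rm Isom}(P,P')$ with $P'\simeq P$, which is open in $\proj^3$.
\end{proof}

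\subsection{Stabilizers}

By a \emph{nontrivial element} of a group scheme we mean a geometric point other than $1$,
or a nonzero vector of its Lie algebra. A group scheme without nontrivial elements is trivial.

\begin{lemma}\label{free}
Let $\Gamma$ be $\PGL_2$ or $\PGL_2\times\PGL_2$.

$(1)$ Let a group scheme $G$ act on a variety $Y$, and let $G\to\Gamma$ be a homomorphism
that embeds the general stabilizer.
Suppose that, in some dense open set and for every nontrivial element $\sigma$ of $\Gamma$,
the points fixed by a lift of $\sigma$ have codimension $\geq\dim\Gamma$. Then the action is almost free.

$(2)$ The eigenspaces of a nontrivial element of $\PGL_2$ on $V_m$ have codimension $\geq\lceil m/2\rceil$.
Those of a nontrivial element of $\PGL_2\times\PGL_2$ on $V_m\otimes k^2$ have codimension $\geq2\lceil m/2\rceil$.

$(3)$ Let $\sigma$ be an operator on an $n$-dimensional space $M$ whose eigenspaces have codimension $\geq s$.
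The locus of $\sigma$-invariant subspaces in $\Gr(r,M)$ has codimension at least $\min(rs,n-r)$,
and at least $\min((n-r)s,r)$.
\end{lemma}

\begin{proof}
(1) The projectivized Lie algebra of $\Gamma$ has dimension $<\dim\Gamma$.
So the general stabilizer is finite and reduced, of bounded order.
The points of $\Gamma$ of bounded order also form a set of dimension $<\dim\Gamma$.

(2) For a diagonal element, consecutive monomials have different eigenvalues.
Any other element is conjugate to $t\mapsto t+1$ or to $d/dt$.
Its eigenvectors are constants or, in positive characteristic, polynomials in one polynomial of degree $\chr k$.
For $(\sigma_1,\sigma_2)$ with $\sigma_1$ nontrivial, filter $k^2$ by a $\sigma_2$-invariant line.
If $\sigma_1$ is trivial, the codimension is at least $m+1$.

(3) The subspaces contained in an eigenspace have codimension $\geq rs$.
In any other invariant subspace, a general vector $v$ is independent of $\sigma v$.
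Among the subspaces containing $v$, those containing $\sigma v$ have codimension $n-r$.
This gives the first bound, and the second follows by duality.
\end{proof}

In particular, $\PGL_2$ acts almost freely on $\prod\proj V_{m_i}$ if $\sum\lceil m_i/2\rceil\geq3$,
for instance on $\proj V_m$ with $m\geq5$.

\begin{lemma}\label{fiber}
$(1)$ Let $n\geq4$. A general form of degree $n$ in $u,v$, taken modulo $u^2v^2$ and up to scalar,
has trivial stabilizer in the subgroup of $\PGL_2$ preserving $uv=0$.

$(2)$ A general pencil of conics has stabilizer $\mathfrak{S}_4$ in $\PGL_3$.
The stabilizer becomes trivial if a general line or conic is also fixed.
\end{lemma}

\begin{proof}
(1) The remaining coefficients are $(c_0,c_1,c_{n-1},c_n)$.
The substitution $v\mapsto\lambda v$ multiplies $c_1/c_0$ by $\lambda$, so $\lambda=1$.
An element exchanging the two points gives $(c_n,\lambda c_{n-1},\lambda^{n-1}c_1,\lambda^nc_0)$.
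Proportionality forces $\lambda=c_1c_n/c_0c_{n-1}$ and $\lambda^n=(c_n/c_0)^2$, which fails for general $c_1$.

(2) The pencil is determined by its four base points, which are reduced and in general position.
\end{proof}

The next lemma produces invariant subbundles that do not come from subrepresentations.

\begin{lemma}\label{divisor}
Let $G$ act on $W$ and on $\proj^1$.
Suppose that $\dim W/G>0$ and that the general stabilizer of $W$ acts trivially on $\proj^1$.
Given a dense invariant open set $\Omega\subset W\times\proj^1$,
there is an equivariant rational map $W\dashrightarrow\proj V_2$, $w\mapsto D_w$, defined over $k$,
with $\{w\}\times D_w\subset\Omega$ for general $w$.
\end{lemma}

\begin{proof}
After shrinking $W$, the stack $[W/G]$ is a gerbe over $W/G$ (\cite{St} Tag 06RC).
The representation $H^0(T_{\proj^1})\simeq V_2$ gives a vector bundle on it on which the stabilizers act trivially.
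So it descends to a vector space over $K=k(W)^G$.
The condition on $D_w$ defines a dense open subset of this space, which has a $K$-point since $K$ is infinite.
\end{proof}


\section{The case of a unique conic bundle}\label{sec:unique}

In this section $\gamma>0$, $d+\beta\geq0$ and $(d,\alpha,\beta)\ne(0,0,0)$.
Let $S\subset X$ be the surface $p=0$. Its general fiber $S_t$ is a smooth conic.
The quotient $Y=V/U_F$ is a vector bundle over an open set of forms $p$,
with fiber $H^0(S,\mathcal{L})$ for $\mathcal{L}=\sheaf_X(2)\otimes\sheaf(-f_1)$.

In each case we choose a proper equivariant subbundle $Y'\subset Y$.
Then $W=Y/Y'$ is a tower for $G/U_F$. Let $H$ be its general stabilizer.
An element of $G/U_F$ that is trivial on $X$ only rescales $p$ and $q$,
so $H$ acts faithfully on $X$, and hence on $S$.
By Proposition \ref{criterion} it is enough that $H=1$ and that the rank of $Y'$ be at least the level.
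By Lemma \ref{level}, rank $6$ always suffices, and rank $4$ suffices when $\gamma=1$.

\subsection{The case $d>0$, $\beta>0$}\label{ssec:first}

Take $Y'=\{q_{33}x_3^2\}$, of rank $d+\alpha+2\beta+\gamma+1\geq\gamma+4$.
By Lemma \ref{disc}, $\Delta(p)$ is a general form of degree $\geq5$, so $H$ acts trivially on $\proj^1$.
Since $\beta>0$, it preserves the line $x_3=0$, which meets a general $S_t\simeq\proj^1$ in two distinct points $uv=0$.
It also preserves the general binary quartic $q|_{S_t}$, modulo $u^2v^2$ and up to scalar.
By Lemma \ref{fiber} (1), $H$ is trivial on $S_t$. Hence $H=1$.

\subsection{The case $d>0$, $\beta=0<\alpha$}

Let $Y'$ consist of the quadratic forms in $x_2,x_3$.
The group acts on $\proj^1\times\proj^1$, with coordinates $[x_2,x_3]$ on the second factor. The form
\begin{equation*}
m=p_{11}(q_{12}x_2+q_{13}x_3)-q_{11}(p_{12}x_2+p_{13}x_3)
\end{equation*}
is the coefficient of $x_1$ in $p_{11}q-q_{11}p$, and is a covariant of $W$.
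Its two coefficients are linearly independent, since $d>0$.

The form $\Delta(p)$ is general of degree $3d+\alpha$, which is $\geq5$ unless $d=\alpha=1$.
In that case $p_{11}$ is a nonzero constant,
so $\Delta(p)$ and $m$ give a general point of $\proj V_4\times\Gr(2,V_{\gamma+1})$.
By Lemma \ref{free}, $H$ acts trivially on the first $\proj^1$ in all cases.
As it preserves $m$ up to scalar, it also acts trivially on the second.
The projection $S\dashrightarrow\proj^1\times\proj^1$ is birational or separable of degree $2$.
So $H$ is trivial or is generated by the covering involution.

Four general points of $S_t$ are not preserved by that involution.
By Lemma \ref{divisor} we can choose $D_w$ so that this holds for the zeros of $q$ on $S_t$,
for $t\in D_w$ and a general lift $q$ of $w\in W$.
Let $Y''_w\subset Y'$ consist of the forms whose coefficients vanish on $D_w$.
Then $Y/Y''$ is a tower, and it is almost free because it remembers $q|_{S_t}$.
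The affine bundle $Y\to Y/Y''$ has rank $3(d+\alpha+\gamma-1)\geq6$, so Proposition \ref{criterion} applies.

\subsection{The case $d>0$, $\alpha=\beta=0$}

Here $S\subset\proj^1\times\proj^2$ has bidegree $(d,2)$, the bundle $\mathcal{L}$ is very ample,
and $Y$ has rank $6d+5\gamma+5$.
We choose a divisor $D_p\subset\proj^1$ and let $Y'$ consist of the sections vanishing on the fibers of $S$ over $D_p$.
Its corank is positive and at most $5\deg D_p$.

Let $d\geq2$. The stabilizer of $S$ in $\aut(X)$ is trivial on $\proj^1$ by Lemma \ref{disc}.
It then fixes three general conics, so it is trivial by Lemma \ref{fiber} (2).
Take $D_p$ from Lemma \ref{divisor}. Then $H=1$, and $Y'$ has rank $\geq12$.

Let $d=1$, so that $\gamma\geq2$ by \eqref{eqn:genus}. Take $D_p=\{\Delta(p)=0\}$.
The stabilizer $\mathfrak{S}_4$ of $S$ acts faithfully on the union of the three singular fibers.
Since $\mathcal{L}$ is very ample, it acts faithfully, hence almost freely, on the projectivized fiber of $Y/Y'$.
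Thus $H=1$, and $Y'$ has rank $\geq5\gamma-4\geq6$.

\subsection{The case $d=0$, $\beta>0$}

Over $\bar{k}$ a general $p$ can be brought to the form $x_1x_2+cx_3^2$, with $c$ general of degree $\alpha+2\beta\geq2$.
Then $H^0(S,\mathcal{L})$ is the space of forms $q$ with $q_{12}=0$.
The lines $x_1=0$ and $x_2=0$ are the tangents to $S_t$ at its two points on $x_3=0$.
Hence $Y'=\{q_{11}x_1^2+q_{22}x_2^2\}$ is an equivariant subbundle defined over $k$,
and $H$ acts on $x_1,x_2,x_3$ by monomial substitutions. The rank of $Y'$ is $2\gamma+2$.

The group $H$ preserves the divisors of $c$ and of $q_{33}$, and $\deg q_{33}\geq3$.
So it is trivial on $\proj^1$.
It cannot exchange $x_1$ and $x_2$, because $q_{13}$ and $q_{23}$ are not proportional.
Since $q_{13},q_{23},q_{33}$ are nonzero, it multiplies all $x_i$ by the same scalar. Thus $H=1$.

\subsection{The cases $d<0$ and $d=\beta=0<\alpha$}

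If $d<0$, then $\alpha,\beta>0$ and $p_{11}=p_{12}=0$.
If $d=\beta=0<\alpha$, then $p_{11}=0$, and a constant change of $x_2,x_3$ makes $p_{12}=0$.
In both cases
\begin{equation*}
p=p_{13}x_1x_3+p_{22}x_2^2+p_{23}x_2x_3+p_{33}x_3^2.
\end{equation*}
The line $x_3=0$ is the tangent to $S_t$ at $[1,0,0]$, so it is determined by $p$,
and $H$ acts by triangular substitutions.
Take $Y'=\{q_{33}x_3^2\}$, of rank $a+2\alpha+2\beta+1$.

If $d<0$, the rank is $\geq5$ and the level is $\leq3$.
If $d=\beta=0$, then \eqref{eqn:genus} gives $a+2\alpha=\alpha+\gamma\geq4$, so the rank is again $\geq5$.
The level is then $\leq4$, because in case (2) of Lemma \ref{level} the number $e_2=f_2-e_1$ is even.
In both cases $\deg q_{23}=a+2\alpha+\beta\geq3$.

It remains to show $H=1$. Put $x_3=1$, $x_2=u$, and eliminate $x_1$ using $p=0$.
Then $q$ becomes a polynomial $\sum_{i=0}^4Q_iu^i$ whose coefficients are homogeneous rational functions on $\proj^1$.
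A point of $W$ determines it up to the constant term. We have
\begin{equation*}
Q_4=\frac{q_{11}p_{22}^2}{p_{13}^2}, \qquad
Q_3=\frac{2q_{11}p_{22}p_{23}}{p_{13}^2}-\frac{q_{12}p_{22}}{p_{13}},
\end{equation*}
while $Q_2-q_{22}$ and $Q_1-q_{23}$ involve neither $q_{22}$ nor $q_{23}$.
A unique translation of $u$ brings the polynomial, modulo its constant term, to the form
\begin{equation*}
Q_4u^4+Ju^2+J'u \quad (\chr k\ne2), \qquad Q_4u^4+Q_3u^3+J'u \quad (\chr k=2).
\end{equation*}
In characteristic $2$ we put $J=q_{12}$.
The functions $J,J'$ are unchanged by unipotent triangular substitutions,
and diagonal ones multiply them by constants.
So they are eigenvectors for the image of $H$ in $\PGL_2$.
The kernel of $H\to\PGL_2$ acts on the normalized coordinate by $u\mapsto\lambda u$,
with $\lambda^2=\lambda$ or $\lambda^4=\lambda^3$. Hence this kernel is trivial.

Now vary $q_{22}$, or $q_{12}$ in characteristic $2$, and then $q_{23}$, keeping the other coefficients fixed.
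Then $J$ runs over a translate of $V_n$ with $n\geq1$, and for each $J$ the function $J'$ runs over a translate of $V_{n'}$ with $n'\geq3$.
The eigenvectors of a nontrivial $\sigma$ in a translate of $V_n$ lie in finitely many affine subspaces,
each a point or parallel to an eigenspace in $V_n$.
So $\sigma$ imposes at least $\lceil n/2\rceil+\lceil n'/2\rceil\geq3$ conditions, and $H=1$ by Lemma \ref{free}.


\section{The case of a pencil of conic bundles}\label{sec:pencil}

In this section $\gamma=0$ and $(\alpha,\beta)\ne(0,0)$, so that $g+3=6a+8\alpha+4\beta$.
We choose a bundle of translations $V'$, put $W=V/V'$, and let $H\subset G$ be the general stabilizer of $W$.

\subsection{The case $\alpha>0$}

The pair $(p_{11},q_{11})$ defines a quotient representation of $V$. Over its nonzero vectors take
\begin{equation*}
V'=\{(p_{11}h,\,q_{11}h)\},
\end{equation*}
where $h$ is a multiple of $x_3^2$ if $\beta>0$, and a quadratic form in $x_2,x_3$ if $\beta=0$.
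This is an equivariant bundle, and $W$ is a tower.
If $\beta=0$, the rank is $3(2\alpha+1)\geq9$.
If $\beta>0$, the rank is $2\alpha+2\beta+1\geq5$.
Then the level is $\leq2$ in case (1) of Lemma \ref{level};
in case (2) both $\alpha$ and $\beta$ are even and the rank is $\geq9$.
So it suffices to show $H=1$.

The form $r=p_{11}q-q_{11}p$ is a covariant of $W$.
For coprime $p_{11},q_{11}$ we have $p_{11}V_n+q_{11}V_n=V_{n+a}$ when $n\geq a$.
So $r$ is a general form with $r_{11}=0$ and $\deg r_{12}=2a+\alpha>0$.
By Lemma \ref{disc}, $\Delta(r)$ is general of degree $6a+4\alpha+2\beta\geq(g+3)/2\geq5$.
Thus $H$ is trivial on $\proj^1$.

Let $S=\{r=0\}$. If $\beta>0$, the forms $p$ and $q$ restrict on $S_t$ to multiples of one general quartic,
known modulo $x_3^2$. So $H$ is trivial on $S$, as in \S\ref{ssec:first}.
If $\beta=0$, then $H$ preserves $r_{12}x_2+r_{13}x_3$ up to scalar, and $r_{12},r_{13}$ are independent.
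So $H$ is trivial on $\proj^1\times\proj^1$, onto which $S$ projects birationally.
In both cases $H\subset\aut F=\GL_2$.
It fixes the matrix of coefficients of $x_1^2$ and $x_1x_2$ in $(p,q)$, whose determinant is $r_{12}\ne0$.
Hence $H=1$.

\subsection{The case $\alpha=0$, $a>0$}\label{ssec:a>0}

For $\alpha=0<\beta$ write
\begin{equation*}
p=p_0+p_1x_3+p_{33}x_3^2, \qquad q=q_0+q_1x_3+q_{33}x_3^2,
\end{equation*}
where $p_0,q_0$ are quadratic and $p_1,q_1$ are linear in $x_1,x_2$.
Take the subrepresentation $V'=\{(p_{33}x_3^2,q_{33}x_3^2)\}$, of dimension $2(a+2\beta+1)$.
The unipotent radical $U$ of $G$ consists of the substitutions $x_i\mapsto x_i+u_ix_3$, $i=1,2$.
On $W$ it adds the derivatives $(\partial_up_0,\partial_uq_0)$ to $(p_1,q_1)$.
Since the polar form of $p_0$ is generically nondegenerate, we get an exact sequence
\begin{equation*}
0\to\sheaf(\beta)^{\oplus2}\to\sheaf(a+\beta)^{\oplus4}\to\mathcal{N}\to0.
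\end{equation*}
Let $H_0\subset G/U$ be the stabilizer of a general $(p_0,q_0)$.
Then $H\cap U=1$, and $H$ embeds in the stabilizer in $H_0$ of a general vector of $H^0(\mathcal{N})$.
So far $a=0$ is allowed.

Now let $a>0$. The resultant of $p_0,q_0$ is a reduced form of degree $4a$,
and the three coefficients of $p_0\wedge q_0$ are linearly independent.
Indeed, for $p_0=x_1(Ax_1+Bx_2)$ and $q_0=x_2(A'x_1+B'x_2)$
the resultant is $\pm AB'(AB'-A'B)$ and the coefficients are $AA'$, $AB'$, $BB'$.
By the first property, the image of $H_0$ in $\PGL_2$ is finite and reduced.
By the second, its kernel acts by scalars on $\wedge^2\Sym^2\langle x_1,x_2\rangle$, hence on $\langle x_1,x_2\rangle$.
So the kernel is the group $\Gm$ of scalings of $x_3$, which acts on $H^0(\mathcal{N})$ with weight one.
The sheaf $\mathcal{N}(-1)$ has positive rank and is globally generated,
so an element that moves $\proj^1$ cannot act on $H^0(\mathcal{N})$ by a scalar.
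Therefore $H=1$. As $\dim V'\geq10$ unless $a=\beta=1$, Proposition \ref{criterion} settles all other cases.

If $a=\beta=1$, then $g=7$, $E=\sheaf(3)^{\oplus2}\oplus\sheaf(4)$, $F=\sheaf(5)^{\oplus2}$ and $\dim V'=8$.
The tensor $(p_0,q_0)\in(V_1\otimes k^2)\otimes\Sym^2\langle x_1,x_2\rangle$ spans a general hyperplane of $V_1\otimes k^2$.
Such a hyperplane is a point of the factor ${\rm Isom}(\proj^1,\proj^1)$ of \eqref{eqn:L/T} that belongs to $F$.
By the slice method $V/G\sim V^{\flat}/G^{\flat}$, where $G^{\flat}$ is the stabilizer of the base point of this factor
and $V^{\flat}\supset V'$ is a linear subspace.
Deleting that factor from \eqref{eqn:L/T} shows that $G^{\flat}$ has level $\leq6$.
It acts almost freely on $V^{\flat}/V'$, so Proposition \ref{criterion} applies.

\subsection{The case $\alpha=a=0$}

We keep the notation of \S\ref{ssec:a>0}. Now $\beta\geq3$, the forms $p_0,q_0$ are constant,
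and $H^0(\mathcal{N})=V_{\beta}\otimes N$ with $\dim N=2$.
The pencil $\langle p_0,q_0\rangle$ lies in the dense orbit of $\PGL\langle x_1,x_2\rangle$ on the plane of pencils.
Its stabilizer $Z$ has dimension one and acts on $\proj N$. Let $\bar{Z}\subset\PGL(N)$ be the image.

We claim that $\bar{Z}$ contains no conjugacy class of nontrivial elements of $\PGL(N)$.
For geometric points this holds by dimension.
If $\chr k\ne2$, then $\bar{Z}$ is smooth and the same applies to its Lie algebra.
If $\chr k=2$, then $\partial_up_0=p_{12}(u_1x_2+u_2x_1)$ and likewise for $q_0$.
So $\proj N=\proj\langle x_1,x_2\rangle$ and $\bar{Z}=Z$.
A class contained in ${\rm Lie}\,Z$ would then consist of vector fields vanishing on the dense orbit of pencils,
whereas $\PGL_2$ acts faithfully on that plane.

It follows that $\PGL_2\times\bar{Z}$ acts almost freely on $\proj(V_{\beta}\otimes N)$.
Indeed, let $(\sigma,z)$ fix the class of a tensor $\phi$ of rank $2$, with span $\Lambda\subset V_{\beta}$.
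Then $\Lambda$ is $\sigma$-invariant, and $z$ is determined by $\sigma$ and $\phi$.
Let $\sigma$ be nontrivial. By Lemma \ref{free} the invariant $\Lambda$ have codimension $\geq2$,
and those on which $\sigma$ is scalar have codimension $\geq4$.
For the others, $z$ runs over a nontrivial conjugacy class as $\phi$ varies with $\Lambda$ fixed,
so $z\in\bar{Z}$ is one more condition. Thus Lemma \ref{free} (1) applies.

Hence $H$ is trivial on $\proj^1$.
Since it fixes $(p_0,q_0)$ and $H\cap U=1$, it acts faithfully on each fiber $X_t$.
By Lemmas \ref{divisor} and \ref{fiber} (2) we can choose $D_w$ so that, for $t\in D_w$ and a general lift $(p,q)$ of $w$,
the pencil $\langle p,q\rangle$ on $X_t$ and the line $x_3=0$ have trivial common stabilizer.
Let $V''_w\subset V'$ consist of the elements vanishing on $D_w$.
Then $V/V''$ is an almost free tower, and $V''$ has rank $2(2\beta-1)\geq10$.
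So $V/G$ is rational by Proposition \ref{criterion}.


\section{The case of tensor products}\label{sec:tensor}

Here $X=\proj^1\times\proj^2$, and there are two series.

(A) If $\gamma=0$, then $g=6a-3$ with $a\geq2$, and $V=M\otimes N$ for the $G$-representations
\begin{equation*}
M=H^0(F^{\vee}\otimes T_{\proj^1}^{2a})=V_a\otimes k^2, \qquad
N=\Sym^2H^0(E\otimes T_{\proj^1}^{-a})=\Sym^2k^3.
\end{equation*}

(B) If $d=0$, then $g=3\gamma-3$ with $\gamma\geq4$, and $p$ is a constant smooth conic.
The slice method gives $V/G\sim\proj(V_{\gamma}\otimes V_4)/(\PGL_2\times\PGL_2)$.
We put $M=V_{\gamma}$, $N=V_4$, and replace $V$ by $M\otimes N$ and $G$ by $(\GL_2/\mu_{\gamma})\times\PGL_2$.
This group has level $\leq6$ by Lemma \ref{level rank one}.

We use the following facts on a Severi--Brauer variety $P$ (see \cite{G-S}).
Its index divides $\dim P+1$ and has the same prime factors as the order of its Brauer class.
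If $r\leq\dim P+1$ is a multiple of the index, $P$ has a twisted linear subvariety $P'$ of dimension $r-1$.
Any such $P'$ has the same class as $P$, and $P$ is birational to the product of $P'$ and a projective space.

\subsection{The case $g>9$}

We start from the fibration used in \cite{Ma2}.
Let $n=\dim N$, which is $6$ in (A) and $5$ in (B).
Then $V$ is equivariantly birational to $\mathcal{S}\otimes N$, where $\mathcal{S}$ is the universal subbundle on $\Gr(n,M)$.
The group acts on $\proj M$ through $\Gamma=\PGL_2\times\PGL_2$ in (A) and through $\Gamma=\PGL_2$ in (B).
By Lemma \ref{free}, the fixed loci in $\Gr(n,M)$ have codimension at least
$\min(4(2a-4),6)=6$ and $\min(3(\gamma-4),5)\geq3$ respectively. So $\Gamma$ acts almost freely.

Thus $\proj\mathcal{S}$ descends to a Severi--Brauer variety over $k(\Gr(n,M))^{\Gamma}$.
It is a linear subvariety of the twist of $\proj M$, whose class is killed by $2$.
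Its index is a power of $2$ dividing $n$, hence divides $2$.
So $\mathcal{S}$ has generically an equivariant subbundle $\mathcal{S}'$ of rank $2$.

Consider the tower $W=(\mathcal{S}/\mathcal{S}')\otimes N$.
Its general stabilizer acts on $M$ by scalars, and therefore fixes $n-2\geq3$ general points of $\proj N$.
By Lemma \ref{fiber} (2) or Lemma \ref{free}, it acts on $N$ by scalars too. Hence it is trivial.
The affine bundle $\mathcal{S}\otimes N\to W$ has rank $2n\geq10$, and Proposition \ref{criterion} applies.

\subsection{The case $g=9$, series (A)}

For a Severi--Brauer surface $P$, let $\Fl(P)$ be its variety of flags.

\begin{lemma}\label{conics}
Let $P,P'$ be Severi--Brauer surfaces over a field, with $[P']=\pm[P]$.
Then the variety of conics on $P$ is birational to $\Fl(P')\times\proj^2$.
\end{lemma}

\begin{proof}
The conics form a Severi--Brauer variety of dimension $5$ whose class is $\pm2[P]=\mp[P]$.
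It is birational to $P''\times\proj^3$, where $P''$ is $P'$ or its dual.
The generic fiber of $\Fl(P')\to P''$ is a conic split by an extension of odd degree, so it is $\proj^1$.
\end{proof}

Write $V=V_2\otimes N'$ with $N'=k^2\otimes\Sym^2k^3$, and let $\Gamma=\PGL_2\times\PGL_3$ act on $\proj N'$.
We first check that $\Gamma$ acts almost freely on $\Gr(3,N')$.
A basis of a general subspace is a $3\times2$ matrix of ternary quadrics.
By the Hilbert--Burch theorem it gives the minimal resolution of a subscheme of length $12$ in $\proj^2$,
and this subscheme determines the matrix up to $\GL_2\times\GL_3$.
The orbits of this group have dimension $\leq12$, the matrices form a space of dimension $36$,
and ${\rm Hilb}^{12}(\proj^2)$ is irreducible of dimension $24$.
So the subscheme consists of $12$ general points, and the endomorphism algebra of the matrix consists of scalars.
Twelve general points have trivial stabilizer in $\PGL_3$, and the assertion follows.
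In particular $G$ acts almost freely on $V$.

Over $K=k(\Gr(3,N'))^{\Gamma}$ the generic torsor gives a conic $P_1$ and a Severi--Brauer surface $P_2$.
The bundle $\proj\mathcal{S}$ descends to a Severi--Brauer surface $P$ of class $[P_1]\pm2[P_2]$.
As $3[P]=0$, we obtain $[P_1]=0$ and $[P]=\pm[P_2]$.

A general point of $\proj(V_2\otimes N')$ is a parametrized conic in $\proj N'$.
Hence the generic fiber of $V/G\dashrightarrow\Gr(3,N')/\Gamma$ is birational to the variety of conics on $P$.
By Lemma \ref{conics} this is birational to $\Fl(P_2)\times P_1\times\proj^1$. Therefore
\begin{equation*}
V/G\sim\proj^1\times(\Gr(3,N')/B)
\end{equation*}
for a Borel subgroup $B\subset\GL_2\times\GL_3$, and this is rational by Lemma \ref{Miyata}.

\subsection{The case $g=9$, series (B)}

We must treat $\proj(V_4\otimes V_4)/(\PGL_2\times\PGL_2)$.
We rewrite it so that the action of the first $\PGL_2$ extends to $\PGL_3$.
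The reductions of matrix problems below are of the kind used in \cite{Scho}.

For a two-dimensional space $\Lambda$, the multiplication pencil
\begin{equation*}
\psi_m\colon\Lambda\to\Hom(\Sym^m\Lambda,\Sym^{m+1}\Lambda)
\end{equation*}
has only scalar endomorphisms.
So $\psi_m^{\oplus r}$ has stabilizer $\GL_r$ in $\GL_{r(m+1)}\times\GL_{r(m+2)}$.
By a dimension count, its orbit is open among the pencils of matrices of this size.

\emph{Step 1.}
A map $\sheaf^{\oplus6}\to\sheaf(4)\otimes\Lambda^{\vee}$ on $\proj^1$ is the same as a pencil $\Lambda\to\Hom(V_4^{\vee},k^6)$.
Comparing with $\psi_4$, we see that a general such map, modulo $\GL_6$,
amounts to an isomorphism $V_4^{\vee}\simeq\Sym^4\Lambda$ up to scalar.
So our quotient is birational to $\Hom(\sheaf^{\oplus6},\sheaf(4)^{\oplus2})$
modulo $\GL_6\times\GL_2$ and $\aut(\proj^1)$.
A general map fits into an exact sequence
\begin{equation*}
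0\to\sheaf(-2)^{\oplus4}\to\sheaf^{\oplus6}\to\sheaf(4)^{\oplus2}\to0,
\end{equation*}
and so does a general map on the left.
Indeed, both conditions are open, and two copies of the sequence defined by $(s^4,s^2t^2,t^4)$ give an example.
Passing from cokernels to kernels, we find that our quotient is birational to $Y/\PGL_2$, where
\begin{equation*}
Y=(\Hom(k^4,k^6)\otimes V_2)/(\GL_4\times\GL_6).
\end{equation*}
This is the moduli space of $6\times4$ matrices of linear forms on $\proj^2$.
The group $\PGL_3$ acts on it, and $\PGL_2$ is the stabilizer of a smooth conic.

\emph{Step 2.}
We show that $\PGL_3$ acts almost freely on $Y$, using the curve of jumping lines (cf.\ \cite{Ba}).
For a line $l\subset\proj^2$, a matrix induces a map
\begin{equation*}
H^1(\sheaf_l(-4))^{\oplus4}\to H^1(\sheaf_l(-3))^{\oplus6}
\end{equation*}
of $12$-dimensional spaces. Its determinant is a sextic form on the dual plane.
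For the $3\times2$ matrix that resolves three non-collinear points, the analogous determinant is a cubic.
It vanishes exactly when $l$ contains one of the points:
the cokernel of $\sheaf_l(-4)^{\oplus2}\to\sheaf_l(-3)^{\oplus3}$ has torsion in that case, and is $\sheaf_l(-1)$ otherwise.
So the sum of two such matrices gives six general lines.
Their union is a stable curve without automorphisms,
since the sets of five nodes on its components are general and pairwise inequivalent.
Automorphism schemes of stable curves are finite and unramified over the base (\cite{D-M} Theorem 1.11).
Hence the sextic of a general matrix has trivial automorphism scheme, which proves the assertion.

Lemma \ref{conics}, applied over $k(Y)^{\PGL_3}$, now gives
\begin{equation*}
Y/\PGL_2\sim\proj^2\times(Y/B)
\end{equation*}
for a Borel subgroup $B\subset\PGL_3$.

\emph{Step 3.}
Write $V_2^{\vee}=\Lambda\oplus kz$ and $B=B'\ltimes\Lambda$,
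where $B'\subset\GL(\Lambda)$ is a Borel subgroup fixing $z$, and $\Lambda$ acts by translating $z$.
A matrix is a linear map $\phi\colon V_2^{\vee}\to\Hom(k^4,k^6)$.
By the slice method we may fix $\phi|_{\Lambda}=\psi_1^{\oplus2}$.
What remains is $\phi(z)\in M_0\otimes\mathfrak{gl}_2$, where $M_0=\Hom(\Lambda,\Sym^2\Lambda)$.
The stabilizer $\GL_2$ acts on $\mathfrak{gl}_2$ by conjugation, $B'$ acts on $M_0$,
and $\Lambda$ translates by $\psi_1(\Lambda)\otimes1$. Thus
\begin{equation*}
Y/B\sim Y_1/(B'\times\PGL_2), \qquad Y_1=(M_0\otimes\mathfrak{gl}_2)/(\psi_1(\Lambda)\otimes1).
\end{equation*}

The map $Y_1\to W=M_0\otimes\mathfrak{pgl}_2$ has a kernel of dimension $4$, and $B'\times\PGL_2$ has level $\leq3$.
A general tensor of $W$ spans a general point of $\Gr(3,M_0)$,
on which $\PGL(\Lambda)$ acts almost freely by Lemma \ref{free} (1) and (3).
So its stabilizer acts by scalars on $\Lambda$, and then by scalars on $\mathfrak{pgl}_2\simeq V_2$.
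Now $\PGL_2$ acts faithfully on $\proj V_2$, and the scalars of $\GL(\Lambda)$ act on $M_0$ with weight one.
Hence the stabilizer is trivial, and $Y/B$ is rational by Proposition \ref{criterion}.


\section{The case of double covers}\label{sec:double}

Finally let $d+\beta<0$. Then $a=0$ by Lemma \ref{inequalities}, $\gamma>0$, and $p$ involves only $x_2,x_3$.
It defines a curve $C'$ on the ruled surface $\Sigma={\rm Proj}\Sym(\sheaf(e_2)\oplus\sheaf(e_3))$. We write
\begin{equation*}
q=q_{11}x_1^2+bx_1+c,
\end{equation*}
where $q_{11}$ is constant, and $b,c$ are linear and quadratic in $x_2,x_3$.
The map $C\to C'$ is finite and flat of degree $2$.
So $C'$ is a smooth separable double cover of $\proj^1$. Its genus is $h=d+\alpha+\beta-1$.

The forms $b$ are the sections of a line bundle $\mathcal{A}$ on $C'$
with direct image $\sheaf(\alpha)\oplus\sheaf(\alpha+\beta)$,
and the forms $c$ modulo $p$ are the sections of $\mathcal{A}^2$. The degree of $\mathcal{A}$ is
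\begin{equation*}
n=2\alpha+\beta+h+1=g+1-2h.
\end{equation*}
The assumption $d+\beta<0$ means $\alpha\geq h+2$. So $n\geq3h+5$, and $n\geq8$ in all cases.
In particular $\mathcal{A}$ is very ample.
The forms $b$ also embed $\Sigma$, so the stabilizer $\Gamma$ of $C'$ in $\aut^0(\Sigma)$ acts faithfully on $C'$.

\subsection{The case $\chr k\ne2$}

By the slice method we normalize $q_{11}=1$ and $b=0$.
After dividing by $U_F$ we get $V/G\sim Y/G'$.
Here $Y$ is the bundle with fiber $H^0(\mathcal{A}^2)$ over the forms $p$,
and $G'$ is the extension of $\aut^0(\Sigma)$ by the scalings of $p$ and $c$ which acts linearly on the pairs $(p,c)$.
If $\beta>0$, the reductive quotient of $G'$ is split of semisimple rank one.
If $\beta=0$, then $G'$ is the product of such a group with $\PGL_2$, since $p$ and $c$ are quadratic in $x_2,x_3$.
So $G'$ has level $\leq6$.

Let $R\subset C'$ be the ramification divisor, of degree $2h+2$,
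and let $Y'\subset Y$ have fiber $H^0(\mathcal{A}^2(-2R))$.
We have $\deg\mathcal{A}^2(-2R)\geq2h+6$.
So $Y'$ has rank $\geq h+7$, and $Y/Y'$ has fiber $H^0(\mathcal{A}^2|_{2R})$.
By Proposition \ref{criterion} it suffices to see that $\Gamma$ acts almost freely on $\proj H^0(\mathcal{A}^2|_{2R})$.
For $h=0$ this is Lemma \ref{fiber} (1).
For $h\geq1$ there are at least four branch points, so $\Gamma$ is finite and reduced.
An element fixing $R$ pointwise is the identity or the covering involution, and the latter is nontrivial on $2R$.
So $\Gamma$ acts faithfully on $2R$, hence faithfully and almost freely on $\proj H^0(\mathcal{A}^2|_{2R})$.

\subsection{The case $\chr k=2$}

Let $U\subset G$ be the product of $U_F$ and the group of substitutions $x_1\mapsto x_1+u$, $u\in H^0(\mathcal{A})$.
Then $G=G'\ltimes U$, where $G'$ has level $\leq6$ by Lemma \ref{level}.
As a $G'$-representation $V=W\oplus V'$, with $W=\{(p,q_{11},b)\}$ and $V'=\{c\}$.
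The group $U$ acts trivially on $V/V'=W$. On the fibers it acts by translations through the homomorphism
\begin{equation}\label{eqn:AS}
U\to V', \qquad (u,c')\mapsto q_{11}u^2+bu+c'p.
\end{equation}

The action of $G'$ on $W$ is almost free.
Indeed, a general stabilizer preserves the divisor of $b$ on $C'$, which is reduced of degree $n\geq8$.
No nonzero vector field on $C'$ preserves such a divisor.
No other nontrivial element of $\Gamma$ does either.
For $h=0$ this follows from Lemma \ref{free}.
For $h\geq1$ it holds because $\Gamma(\bar{k})$ is finite and acts faithfully on $|\mathcal{A}|$.
So the stabilizer is trivial on $\Sigma$ and only rescales $x_1$, $p$ and $q$.
Since it fixes $p$, $q_{11}$ and $b$, it is trivial.

The map \eqref{eqn:AS} therefore descends to a homomorphism of vector groups over $K=k(W)^{G'}$,
and $k(V)^G$ is the function field of its cokernel.
A quotient of a split unipotent group is split, so this cokernel is an affine space over $K$.
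Its dimension is $h^0(\mathcal{A}^2)-h^0(\mathcal{A})=n\geq8$.
Thus $V/G\sim\A^n\times(W/G')$ is rational by Proposition \ref{criterion}.
All cases of Theorem \ref{main} are now proved.


\end{document}
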